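\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Large deviations of quantum transport\\ in the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

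\begin{document}
\maketitle

\begin{abstract}
We prove a large deviation principle for the position of a quantum particle in an i.i.d.\ potential on $\Z^d$, on the ballistic scale and under the disorder-averaged law. It holds in every dimension and at every strength of disorder, and no average over time is taken. The rate function is the height of a mountain pass in the complex energy plane, for a function built from the annealed Lyapunov norm of the Green's function. As an application, we obtain the exact averaged light cone profile of disordered free fermions.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Anderson model describes a quantum particle in a disordered solid. It is the random operator $H=A+V$ on $\ell^2(\Z^d)$, where $A$ is the adjacency operator of the lattice and the values $V_x$ of the potential are independent with a common law $\mu$. Throughout, $d\ge1$ and
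\begin{equation}\label{e:mu}
\mu \text{ is supported on } J=[-w,w], \text{ and } \mu\ge c_\mu\,\mathrm{Leb} \text{ on } J \text{ for some } c_\mu>0 .
\end{equation}
The standard example is the uniform law, with any disorder strength $w>0$.

Start the particle at the origin and measure its position $X_t$ at time $t$. After averaging over the disorder, the law of $X_t$ is
\[
\nu_t(x)=\E\,\big|\langle\delta_x,e^{-itH}\delta_0\rangle\big|^2 .
\]
The bound of \citet{LR} shows that $\nu_t(x)$ is exponentially small when $|x|/t$ is large. At strong disorder it is exponentially small in $|x|$ at all times \citep{Aiz}. These are upper bounds. Does $\nu_t$ decay along each ray $x=vt$ at a definite exponential rate?

\begin{theorem}\label{t:main}
There is a function $I:\R^d\to[0,\infty)$ with compact sub-level sets such that for every Borel set $F\subset\R^d$,
\[
-\inf_{F^\circ}I\le\liminf_{t\to\infty}\frac1t\log\P(X_t/t\in F)\le\limsup_{t\to\infty}\frac1t\log\P(X_t/t\in F)\le-\inf_{\bar F}I .
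\]
It is given by \eqref{e:I} below.
\end{theorem}

This is a quantum counterpart of the averaged large deviation principle of \citet{Var} for random walk in a random environment. Nothing is assumed about the spectral type of $H$, and the time is fixed rather than averaged. The theorem concerns the averaged law only. We do not treat the almost sure version, or laws such as the Bernoulli law that fail \eqref{e:mu}.

\subsection{The rate function}

Let $M=2d+w$, $\Sigma=[-M,M]$ and $\Omega=\C\setminus\Sigma$. For $z\in\Omega$ let $G(x,y)=G(x,y;z)$ be the kernel of $(H-z)^{-1}$. We write $|\cdot|$ for the $\ell^1$-norm on $\R^d$, and $\|Y\|=(\E|Y|^2)^{1/2}$ for a random variable $Y$.

\begin{theorem}\label{t:norm}
For each $z\in\Omega$ there is a norm $\gamma_z$ on $\R^d$ such that, uniformly for $z$ in compact subsets of $\Omega$,
\begin{equation}\label{e:shape}
-\gamma_z(x)-o(|x|)\le\log\|G(0,x;z)\|\le-\gamma_z(x)+C\log(2+|x|).
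\end{equation}
The function $z\mapsto-\gamma_z(v)$ is continuous, subharmonic, invariant under conjugation, and convex on each component of $\R\setminus\Sigma$. Moreover,
\begin{equation}\label{e:gbounds}
|v|\log\frac{\max(|z|-w,2d)}{2d}\le\gamma_z(v)\le C|v|\log\Big(2+|z|+\frac1{\dist(z,\Sigma)}\Big),
\end{equation}
where this last constant depends only on $d$ and $\mu$.
\end{theorem}

A \textbf{crossing path} is a polygonal path in $\{\Im z\ge0\}\setminus\Sigma$ that starts in $(-\infty,-M)$ and ends in $(M,\infty)$. Then
\begin{equation}\label{e:I}
I(v)=2\sup_\Gamma\ \min_{z\in\Gamma}\big(\gamma_z(v)-\Im z\big),
\end{equation}
where the supremum is over all crossing paths. Thus $-I(v)/2$ is the height of the lowest pass of $\Im z-\gamma_z(v)$ by which one can travel over the spectrum.

\subsection*{Applications and the proof}

In Section \ref{s:app} we identify the slope of $I$ at the origin as an inverse localization length. We also deduce the existence of growth rates for all exponential moments of $X_t$, and of the averaged light cone profile for free fermions.

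The upper bound in Theorem \ref{t:main} follows by writing $e^{-itH}$ as a contour integral of $e^{-izt}G$. The lower bound says that this oscillatory integral does not cancel. We do not know that $\gamma_z$ is harmonic, so steepest descent is not available. Nor can two journeys simply be concatenated in time, since energy is conserved.

We show instead that the Green's functions of different potentials generate all holomorphic functions of the right size. First, a linear combination over potentials turns $G(0,y)$ into a product of $N$ independent factors. Next, a division lemma expresses any holomorphic function of the right size through such products, with coefficients that are close to polynomials of low degree. A polynomial in $H$ of low degree moves the particle only a short distance. It then suffices to find one holomorphic function whose contour integral is large, and we get it from a $\bar\partial$ equation.

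If the pass lies on the spectrum, the particle arrives early and has to wait. To cover this case we place a trap of fixed size in each of the $N$ factors.

\subsection*{A brief review of earlier work}

Decay rates along rays appear already in \citet{LR}. \citet{KHN} call them velocity-dependent Lyapunov exponents and use them to describe operator spreading. To our knowledge, their existence had not been proved for the Anderson model in any dimension.

For translation invariant dynamics, \citet{ST} found large deviation asymptotics for quantum walks on $\Z$, and \citet{CJWW} proved large deviation upper bounds in all dimensions. Large deviation results for quantum walks with noise that changes in time are due to \citet{Joye} and \citet{HJ}. For static potentials, contour integration is a standard route to upper bounds without time averaging; see \citet{DT} and \citet{SS}.

For real $z$ outside $\Sigma$, the Green's function is a sum of terms of one sign. It then belongs to the theory of random walks in nonnegative potentials, where Lyapunov norms and large deviations are well understood \citep{Zer,Flu}. Exponents for moments of the Green's function on trees were studied by \citet{AW}. \citet{Mac} showed that averaged and typical decay rates of eigenfunctions can differ in one dimension.

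Our proof borrows several ideas. Varying a few values of the potential, and decoupling by Dirichlet conditions, come from the fractional moment method \citep{AM,ASFH}. The division lemma is the Koszul complex argument of \citet{Hor67}; see also \citet{Sko}. The traps use the principle of the Larmor clock \citep{But}: a shift of the potential in a region is conjugate to the time spent there.

\subsection*{Organization}

Section \ref{s:app} contains the applications. Section \ref{s:prelim} collects resolvent estimates, and Section \ref{s:norm} proves Theorem \ref{t:norm}. In Section \ref{s:blocks} we factor the Green's function into independent blocks, and in Section \ref{s:cx} we prove two lemmas in complex analysis. The upper and lower bounds of Theorem \ref{t:main} are proved in Sections \ref{s:upper} and \ref{s:lower}.

\section{Applications}\label{s:app}

The first statement uses only Theorem \ref{t:norm} and the definition \eqref{e:I}. Let $\gamma_*(v)=\inf_{z\in\Omega}\gamma_z(v)$.

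\begin{proposition}\label{p:I}
The function $I$ is finite, $I(0)=0$, and $I(v)/|v|\to\infty$ as $|v|\to\infty$. For each $v$, the ratio $I(sv)/s$ is nondecreasing in $s>0$ and converges to $2\gamma_*(v)$ as $s\downarrow0$.
\end{proposition}

\begin{proof}
Clearly $I(0)=0$. We have $I(sv)/(2s)=\sup_\Gamma\min_\Gamma(\gamma_z(v)-\Im z/s)$, which is nondecreasing in $s$. Paths of small height show that it is at least $\gamma_*(v)$.

Conversely, let $v\neq 0$ and fix $z_0$ with $\Im z_0>0$. If $\Gamma$ misses the vertical ray above $z_0$, then $z_0$ lies in the unbounded component of the complement of $\Gamma\cup\bar\Gamma$. There $-\gamma_z(v)$ is subharmonic and tends to $-\infty$ at infinity, so $\min_\Gamma\gamma_z(v)\le\gamma_{z_0}(v)$. Hence
\[
\frac{I(sv)}{2s}\le\max\Big(\gamma_{z_0}(v),\ \sup_{a\ge0}\big[\gamma_{z_0+ia}(v)-(\Im z_0+a)/s\big]\Big).
\]
By \eqref{e:gbounds} the right side is finite, and it equals $\gamma_{z_0}(v)$ for small $s$. Finally, three sides of the rectangle $[-R,R]\times[0,R]$ form a crossing path when $R>M$. This path gives $I(v)\ge2|v|\log\frac{R-w}{2d}-2R$.
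\end{proof}

\begin{corollary}
For every $q\in\R^d$,
\[
\lim_{t\to\infty}\frac1t\log\sum_xe^{q\cdot x}\nu_t(x)=\sup_v\big(q\cdot v-I(v)\big).
\]
\end{corollary}

\begin{proof}
Apply Varadhan's lemma \citep[Theorem 4.3.1]{DZ}. Its moment condition follows from \eqref{e:upper} below, applied to the rectangles above.
\end{proof}

\begin{example}[Free fermions]
For lattice fermions with one-particle Hamiltonian $H$, the anticommutator $\{c_x(t),c_0^*\}$ is the scalar $\langle\delta_x,e^{-itH}\delta_0\rangle$. Theorem \ref{t:main} therefore gives
\[
\lim_{\delta\downarrow0}\ \liminf_{t\to\infty}\ \frac1t\log\max_{|x-vt|\le\delta t}\E\big|\{c_x(t),c_0^*\}\big|^2=-I(v),
\]
and the same with $\limsup$. So the averaged velocity-dependent Lyapunov exponent exists and equals $-I(v)$.
\end{example}

\begin{example}[Strong disorder]
Let $\mu$ be uniform and $w$ large. \citet{AM} show that $\E|G(0,x;z)|^s\le Ce^{-a|x|}$ for some $s\in(0,1)$ and $a>0$, uniformly in nonreal $z$. Since $|G|\le1/|\Im z|$, we get $2\gamma_*(v)\ge a|v|$. By Proposition \ref{p:I}, $I$ has a conical singularity at the origin.
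\end{example}

\section{Preliminaries}\label{s:prelim}

From now on $z$ ranges over a compact set $K\subset\Omega$. Positive constants $c,C$ may depend on $d,\mu,K$, and on the velocity $v$ once it is fixed. For finite vectors and matrices, $|\cdot|_2$ is the Euclidean or operator norm.

For $\Lambda\subset\Z^d$, let $G_\Lambda$ be the Green's function of the restriction of $H$ to $\Lambda$, extended by zero. It is symmetric, also for complex potentials. If $y\in\Lambda'\subset\Lambda$, the resolvent identity gives
\begin{equation}\label{e:gri}
G_\Lambda(x,y)=G_{\Lambda'}(x,y)-\sum_{u\in\Lambda',\ u'\in\Lambda\setminus\Lambda',\ u\sim u'}G_\Lambda(x,u')\,G_{\Lambda'}(u,y).
\end{equation}

\subsection{Exponential decay in the presence of traps}

Let $\cE_\rho=\{w\cos\zeta:|\Im\zeta|\le\rho\}$, a filled ellipse around $J$. Set
\[
h_0(u)=\min\{\rho:u\in\cE_\rho\},\qquad h(z)=\min_{s\in[-2d,2d]}h_0(z-s).
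\]
Then $h$ is continuous, positive on $\Omega$, invariant under conjugation, and at most $C\dist(z,\Sigma)^{1/2}$. Since $h_0$ is harmonic off $J$, both $-h$ and $1/h$ are subharmonic on $\Omega$. For real $|s|>M$ we have $h(s)=\operatorname{arccosh}((|s|-2d)/w)$, so $1/h$ is convex on each component of $\R\setminus\Sigma$.

We will allow complex potentials on at most $N$ balls of radius $r$ in the $\ell^1$-norm, called \textbf{traps}. Their union is $Z$. Fix $0<\beta<\min_Kh$. Constants denoted $C'$ may also depend on $N,r,\beta$. The next lemma is a form of the estimate of \citet{CT}, in which the rate does not depend on the traps.

\begin{lemma}\label{l:CT}
Suppose that $V_x\in J$ for $x\notin Z$ and $V_x\in\cE_{h(z)-\beta}$ for $x\in Z$. Then for every $\Lambda$ the function $G_\Lambda$ exists, and $|G_\Lambda(x,y)|\le C'e^{-c|x-y|}$. Without traps, $C'$ can be replaced by $C$.
\end{lemma}

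\begin{proof}
The point $z$ lies on the boundary of the convex set $\cE_{h(z)}+[-2d,2d]$. Let $e^{i\vartheta}$ be an outer normal there. Since $A$ has norm $2d$, the real part of $e^{-i\vartheta}(z-H)$ on $\ell^2(\Lambda)$ is at least the multiplication operator $\dist(V_x,\partial\cE_{h(z)})$. This is at least $c_0>0$ off $Z$, where $c_0$ depends only on $K$ and $w$, and at least $1/C'$ on $Z$.

Let $d_Z$ be the path distance in which edges meeting $Z$ have length zero. Conjugate by $\exp(c\min(d_Z(\cdot,y),n))$. This changes $H$ by an operator supported off $Z$, of norm at most $c_0/2$ if $c$ is small. So the conjugated operator has an inverse of norm at most $C'$. Let $n\to\infty$ and use $d_Z(x,y)\ge|x-y|-C'$.
\end{proof}

A \textbf{medium} is a deterministic set $\Lambda$ together with a random potential as in Lemma \ref{l:CT}, whose values outside the traps are i.i.d.\ with law $\mu$. Several media are \textbf{coupled sitewise} if the vectors formed by their potentials at different sites outside the traps are independent.

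\subsection{Varying the potential on a finite set}

Let $S\subset\Lambda$ be finite and $\Lambda'=\Lambda\setminus S$. View $V_S$ as a diagonal matrix. The Schur complement formula reads
\begin{equation}\label{e:schur}
G_\Lambda(x,y)=G_{\Lambda'}(x,y)+f_x^{T}(V_S+B)^{-1}f_y,
\end{equation}
where for $s,s'\in S$,
\[
B(s,s')=\mathbf 1_{s\sim s'}-z\mathbf 1_{s=s'}-\sum_{u\sim s,\ u'\sim s'}G_{\Lambda'}(u,u').
\]
Here $f_x=\delta_x$ if $x\in S$, and $f_x(s)=-\sum_{u\sim s}G_{\Lambda'}(x,u)$ otherwise. Neither $B$ nor $f_x$ depends on $V_S$. Without traps,
\begin{equation}\label{e:Bbound}
|(V_S+B)^{-1}|_2\le\frac1{\dist(z,\Sigma)},\qquad|B|_2\le2d+|z|+\frac{4d^2}{\dist(z,\Sigma)}.
\end{equation}
Let $\E_S$ denote the average over $V_S$ with law $\mu^S$, the rest of the potential being fixed.

\begin{lemma}\label{l:extract}
For nonempty $T\subset S$ there is a function $c_T(V_S,B)$, entire in $B$, such that
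\[
\E_S\big[c_T(V_S,B)\,G_\Lambda(x,y)\big]=\sum f_x(s_1)B(s_1,s_2)\cdots B(s_{n-1},s_n)f_y(s_n).
\]
The sum is over all orderings $s_1,\dots,s_n$ of $T$. If $b\ge1$ and $|B|_2\le b$, then $|c_T|\le(Cb)^{2|S|}$, where $C$ depends only on $\mu$.
\end{lemma}

\begin{proof}
For a diagonal matrix $\zeta$, let $Q(\zeta)=\det(\zeta+B)$, and let $\mathcal G(\zeta)$ be the right side of \eqref{e:schur} with $\zeta$ in place of $V_S$. The product $Q\mathcal G$ is affine in each $\zeta_s$. So if $\mu$ has mean $a$ and variance $\sigma^2$,
\[
\mathcal G(\zeta)=\E_S\Big[\mathcal G(V_S)\,\frac{Q(V_S)}{Q(\zeta)}\prod_{s\in S}\Big(1+\frac{(\zeta_s-a)(V_s-a)}{\sigma^2}\Big)\Big].
\]
On the torus $|\zeta_s|=2b$ we have $|Q(\zeta)|\ge b^{|S|}$ and $(\zeta+B)^{-1}=\sum_j(-1)^j\zeta^{-1}(B\zeta^{-1})^j$. Multiply the display by $(-1)^{|T|-1}\prod_{s\in T}\zeta_s$ and average over the torus. The left side becomes the stated sum. The right side defines $c_T$, which does not depend on the choice of $b$.
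\end{proof}

\begin{lemma}\label{l:harnack}
In a medium without traps, let $x\sim x'$ and $y,u,u'$ be sites of $\Lambda$. Then
\begin{enumerate}
\item[(i)] $\|G_\Lambda(x',y)\|\le C\|G_\Lambda(x,y)\|$, and $|G_\Lambda(x,x)|\ge1/C$;
\item[(ii)] $\|G_\Lambda(x',y)G_\Lambda(u,u')\|\le C\|G_\Lambda(x,y)G_\Lambda(u,u')\|$;
\item[(iii)] $\|G_\Lambda(x,u)G_\Lambda(u,y)\|\le C\|G_\Lambda(x,y)\|$.
\end{enumerate}
In (i), $C$ can be taken to be a power of $2+|z|+1/\dist(z,\Sigma)$ that depends only on $d$ and $\mu$.
\end{lemma}

\begin{proof}
Let $S$ consist of $x$ and its neighbours in $\Lambda$. Then $B(x,s)=1$ for $s\in S\setminus\{x\}$. For $T=\{x\}$ and $T=\{x,s\}$, the sum in Lemma \ref{l:extract} equals $f_y(x)$ and $f_y(s)$. By \eqref{e:schur} and \eqref{e:Bbound},
\[
\sup_{V_S}|G_\Lambda(x',y)|^2\le C|f_y|_2^2\le C\,\E_S|G_\Lambda(x,y)|^2 .
\]
This gives the first bound in (i). The second is \eqref{e:schur} with $S=\{x\}$.

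As a function of $V_S$, each Green's function is a multi-affine polynomial divided by $\det(V_S+B)$, whose modulus lies in $[1/C,C]$. For multi-affine polynomials in at most $2d+1$ variables, $\E_S|P_1|^2\,\E_S|P_2|^2\le C\,\E_S|P_1P_2|^2$ by compactness, since $\mu$ has infinite support. Together with the display, this gives (ii).

For (iii), take $S=T=\{u\}$. The sum in Lemma \ref{l:extract} is $f_x(u)f_y(u)$, and $|G_\Lambda(x,u)G_\Lambda(u,y)|\le C|f_x(u)f_y(u)|$.
\end{proof}

\section{The Lyapunov norm}\label{s:norm}

Let $\ell(x)=\ell_z(x)=-\log\|G(0,x;z)\|$. By Lemmas \ref{l:CT} and \ref{l:harnack}, $\ell$ is Lipschitz and $c|x|-C\le\ell(x)\le C(1+|x|)$.

\subsection{Approximate subadditivity}

\begin{lemma}\label{l:subadd}
For all $x,y\in\Z^d$ we have $\ell(x+y)\le\ell(x)+\ell(y)+C\log(2+|x|)$.
\end{lemma}

\begin{proof}
For a finite set $O\ni0$, let $n(O)$ be the largest value of $|G_O(0,u)|$ over sites $u\in O$ that have a neighbour outside $O$. It depends only on $V_O$. Take any potential with values in $J$ that agrees with $V$ on $O$. By \eqref{e:gri} and Lemma \ref{l:CT},
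\begin{equation}\label{e:outside}
|G(0,u')|\le C_1n(O)\qquad\text{for }u'\notin O .
\end{equation}
If $u$ attains $n(O)$, then \eqref{e:gri} also gives
\[
n(O)\le|G(0,u)|+C\sum_{u'\notin O}e^{-c|u-u'|}|G(0,u')| .
\]
By \eqref{e:outside}, there is a constant $r_0$ such that the terms with $|u-u'|>r_0$ contribute at most $n(O)/2$. Hence $|G(0,u')|\ge c\,n(O)$ for some $u'$ within distance $r_0$ of $u$.

Fix $0<\tau\le C$ and start from $O=\{0\}$. As long as $n(O)\ge\tau$, add to $O$ all neighbours of the lexicographically first maximizing site. By Lemma \ref{l:CT}, all sites added are within distance $C(1+|\log\tau|)$ of the origin. So the procedure stops. The final set $O$ has three properties.
\begin{enumerate}
\item[(a)] The event $\{O=O'\}$ depends only on $V_{O'}$.
\item[(b)] If $|G(0,x)|>C_1\tau$, then $x\in O$.
\item[(c)] For every $u\in O$ and every potential that agrees with $V$ on $O$, there is $u'$ with $|u'-u|\le r_0+1$ and $|G(0,u')|\ge c\tau$.
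\end{enumerate}
If no step was made, (c) follows from $|G(0,0)|\ge c$.

Let $V'$ be an independent copy of $V$. Let $\tilde V$ equal $V$ on $O$ and $V'$ elsewhere. By (a), $\tilde V$ has the law of $V$. The resolvent identity gives
\[
G'(x,x+y)=\tilde G(x,x+y)+\sum_{u\in O}G'(x,u)(\tilde V_u-V'_u)\tilde G(u,x+y).
\]
So on the event $\{x\in O\}$, some $u\in O$ has $|\tilde G(u,x+y)|\ge c|G'(x,x+y)|$. Combine this with (c), square, and take expectations:
\[
c\tau^2\,\P(x\in O)\,\|G(0,y)\|^2\le\sum_{u,u'}\|G(0,u')G(u,x+y)\|^2 .
\]
The sum is over $|u|\le C(1+|\log\tau|)$ and $|u'-u|\le r_0+1$. By Lemma \ref{l:harnack}(ii) and (iii), each term is at most $C\|G(0,x+y)\|^2$.

Finally, $|G(0,x)|\le C$ and $\|G(0,x)\|\ge e^{-C(1+|x|)}$. A dyadic decomposition gives $\tau$ with $|\log\tau|\le C(1+|x|)$ and
\[
\tau^2\,\P\big(|G(0,x)|>C_1\tau\big)\ge c\|G(0,x)\|^2/(1+|x|).
\]
Use this $\tau$ together with (b).
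\end{proof}

Iterating the lemma shows that the following limit exists:
\begin{equation}\label{e:gamma}
\gamma_z(x)=\lim_{k\to\infty}\frac{\ell_z(kx)}k=\inf_{k\ge1}\frac{\ell_z(kx)+C\log(2+k|x|)}k .
\end{equation}
It is homogeneous, subadditive, invariant under the symmetries of the lattice, and between $c|x|$ and $C|x|$. So it extends to a norm on $\R^d$. The case $k=1$ gives the upper bound in \eqref{e:shape}.

\subsection{Crossing independent bands}

By symmetry we consider only velocities $v\ne0$ with $v_1\ge v_j\ge0$ for all $j$. Choose $p=p(z)$ in the dual unit ball of $\gamma_z$ with $p\cdot v=\gamma_z(v)$. The dual ball is invariant under signed permutations, so we may take $p_1=\max_j|p_j|\ge c$. By convexity, $p-ae_1$ is also in the dual ball for $0\le a\le2p_1$.

For large $L$, the \textbf{bands} are the sets $\{x:a\le p\cdot x<a+L\}$ with $a\in(L+p_1)\Z$. The words below and above refer to the value of $p\cdot x$.

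\begin{lemma}\label{l:band}
Consider $n_0$ media coupled sitewise, with Green's functions $G^j$ and pairs of points $u_j,u_j'$. Assign $n_j$ bands to the $j$th medium, using no band twice. Suppose that each of these bands lies in the domain of that medium, meets no trap, and has $u_j$ below it and $u_j'$ above it. Then, with $n=\sum_jn_j$,
\[
\Big\|\prod_jG^j(u_j,u_j')\Big\|\le(C'L^C)^{n+n_0}\exp\Big(-nL-c\sum_j\Delta_j\Big),
\]
where $\Delta_j=\max\{0,\ p\cdot(u_j'-u_j)-n_jL,\ (u_j-u_j')\cdot e_1\}$.
\end{lemma}

\begin{proof}
Consider one factor $G_\Lambda(u,u')$. Let $\fB$ be its highest band, and let $\Lambda^-$ be the part of $\Lambda$ that is not above $\fB$. Two applications of \eqref{e:gri} give
\[
G_\Lambda(u,u')=\sum G_{\Lambda^-}(u,x^-)\,G_\fB(x,y)\,G_\Lambda(y^+,u').
\]
Here $(x^-,x)$ runs over the edges through the bottom of $\fB$, and $(y,y^+)$ over the edges through its top. The point $x^-$ is above all lower bands, so we can repeat this with $G_{\Lambda^-}(u,x^-)$. Bound all factors other than the band crossings by Lemma \ref{l:CT}. The crossings of different bands are independent. For small $q\in\R^d$ let
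\[
\tau_q=\sup_{\fB,x}\sum_ye^{q\cdot(y-x)}\|G_\fB(x,y)\|,
\]
with $x,y$ as above. By Minkowski's inequality, for any small vectors $q_j$,
\begin{equation}\label{e:chain}
\Big\|\prod_jG^j(u_j,u_j')\Big\|\le\prod_jC'(C'\tau_{q_j})^{n_j}e^{-q_j\cdot(u_j'-u_j)} .
\end{equation}

To bound $\tau_q$, apply \eqref{e:gri} first to $\fB$ inside the half-space of sites not below $\fB$, and then to this half-space inside $\Z^d$. In each application, let the Green's function of the smaller set join two points near the same face of $\fB$. This gives
\[
\|G_\fB(x,y)\|\le C\sum_{s,s'}e^{-c|x-s|}\,\|G(s,s')\|\,e^{-c|s'-y|},
\]
where $p\cdot s$ and $p\cdot s'$ are within $p_1$ of the bottom and top levels. Hence $\tau_q\le C\sum_se^{q\cdot s}\|G(0,s)\|$, summed over $s$ with $|p\cdot s-L|\le2p_1$. Use Lemma \ref{l:CT} for $|s|\ge CL$ and the upper bound in \eqref{e:shape} for the remaining terms. For a small constant $a>0$, both $p\cdot s$ and $(p-ae_1)\cdot s$ are at most $\gamma_z(s)$. Therefore
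\[
\tau_0\le L^Ce^{-L},\qquad\tau_{-ae_1}\le L^Ce^{-L},\qquad\tau_{ap}\le L^Ce^{-(1-a)L}.
\]
For each $j$, take the best of these three choices in \eqref{e:chain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:norm}]
By \eqref{e:gamma}, $\gamma_z(v)$ is upper semicontinuous in $z$. For lower semicontinuity, fix $z$, the vector $p(z)$ and $L$. Inequality \eqref{e:chain} holds for the same bands at any nearby energy $z'$. By the resolvent identity and Lemma \ref{l:CT}, $\tau_0$ changes by at most $C|z-z'|$. So for $z'$ close to $z$,
\[
\gamma_{z'}(v)\ge\gamma_z(v)\,\frac{L-C\log L}{L+p_1}.
\]
Letting $L\to\infty$ proves continuity.

Fix $z_0$ and $\e>0$. Choose finitely many lattice points $x$ whose directions are $\e$-dense and which satisfy $\ell_z(x)+C\log(2+|x|)<\gamma_z(x)+\e|x|$ at $z=z_0$. These inequalities persist near $z_0$. By Lemma \ref{l:subadd}, $\ell_z(kx)\le k(\gamma_z(x)+\e|x|)$ for all $k\ge1$. Since $\ell_z$ is Lipschitz, $\ell_z(y)\le\gamma_z(y)+C\e|y|$ for all large $y$. Compactness of $K$ completes the proof of \eqref{e:shape}.

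Each $-\ell_z(x)$ is the logarithm of the norm of a holomorphic function, so it is subharmonic. It is also invariant under conjugation. For real $z=s$ with $|s|>M$, the Neumann series writes $|G(0,x;s)|$ as a sum over paths of products of the factors $|s-V_u|^{-1}$, since all paths from $0$ to $x$ have the same parity. These products are log-convex in $s$, so $-\ell_s(x)$ is convex. All three properties pass to the limit. The lower bound in \eqref{e:gbounds} also follows from the Neumann series, and the upper bound follows from Lemma \ref{l:harnack}(i).
\end{proof}

\section{Independent blocks}\label{s:blocks}

Fix $v\neq0$ with $v_1\ge v_j\ge0$, and write $\gamma=\gamma_z(v)$ and $h=h(z)$. Let $\pi(s)$, $s\ge0$, follow a coordinatewise nondecreasing nearest neighbour path, with $|\pi(s)|=\lfloor s|v|\rfloor$ and $|\pi(s)-sv|\le C$.

In this section $t\to\infty$ with all other parameters fixed. Terms $o(t)$ are uniform in $z\in K$ and in the potentials on the traps. We use Lemma \ref{l:band} with $L=\sqrt t$, so its prefactor is $e^{o(t)}$. If all but boundedly many of the bands between $\pi(st)$ and $\pi(s't)$ are assigned, they contribute $(s'-s)t\gamma+o(t)$ to $nL$.

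\subsection{Decoupling}

\begin{lemma}\label{l:decouple}
Fix $\e>0$ and disjoint intervals $[s_i,s_i']\subset[0,1]$, $i=1,\dots,n$. Let $a_i=\pi(s_it)$, $b_i=\pi(s_i't)$ and
\begin{equation}\label{e:slab}
R_i=\{x:\ a_i\cdot e_1-\e v_1t/3\le x_1\le b_i\cdot e_1+\e v_1t/3\}.
\end{equation}
Consider sitewise coupled media with Green's functions $G^0,\dots,G^n$, such that medium $i$ has the same domain and potential as medium $0$ in $R_i$. Suppose that the domains contain all $a_i,b_i$, and that every site missing from a domain is within distance $1$ of some $\pi(st)$ with $s\notin\bigcup_i(s_i,s_i')$. Then
\[
\Big\|\prod_iG^0(a_i,b_i)-\prod_iG^i(a_i,b_i)\Big\|\le\exp\Big(-t\gamma\sum_i(s_i'-s_i)-c\e t+o(t)\Big).
\]
\end{lemma}

\begin{proof}
Replace the factors one at a time. Green's formula in $R_i$ gives
\[
G^0(a_i,b_i)-G^i(a_i,b_i)=\sum_{x\in R_i,\ x'\notin R_i,\ x\sim x'}\big[G^0(a_i,x)G^i(x',b_i)-G^0(a_i,x')G^i(x,b_i)\big].
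\]
By Lemma \ref{l:CT}, the terms with $|x|\ge Ct$ are negligible. There are polynomially many other terms. Each is a product of two legs, and is multiplied by the factors with $j\ne i$.

Assign the bands between $a_j$ and $b_j$ to the factor $j$. Among the bands between $a_i$ and $b_i$, assign those below $x,x'$ to the first leg and those above $x,x'$ to the second. We omit boundedly many bands, so as to avoid $x,x'$, the traps and the missing sites. If $x$ is on the right face of $R_i$, the second leg moves backwards in direction $e_1$ by at least $\e v_1t/3-2$. If $x$ is on the left face, the first leg does. In both cases Lemma \ref{l:band} gives the bound.
\end{proof}

\subsection{Blocks, channels and traps}

Fix $N\ge2$ and $0<\e<N^{-2}$, and let $\theta=(1-(N-1)\e)/N$. Divide $[0,1]$ into $N$ intervals of length $\theta$, separated by gaps of length $\e$. Let $a_i,b_i,R_i$ be as in Lemma \ref{l:decouple} for these intervals. The slabs $R_i$ are disjoint, $a_1=0$, and $b_N=y:=\pi(t)$.

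The sites of $\pi$ strictly between $b_i$ and $a_{i+1}$ form the $i$th \textbf{channel}. Let $T$ be the union of the channels. Let $S$ consist of $T$ and all its neighbours other than the points $b_i,a_{i+1}$, and set $\Lambda=\Z^d\setminus S$. Then $|S|\le CN\e t$. Since $\pi$ is monotone, its part from $a_i$ to $b_i$ lies in $\Lambda$. The two end sites of the $i$th channel have $b_i$ and $a_{i+1}$, respectively, as their only neighbours in $\Lambda$. The other sites of $T$ have no neighbours in $\Lambda$.

Let $o_i$ be the point of $\pi$ at the middle of the $i$th interval. The trap $Z_i$ is the ball of radius $r\ge2$ around $o_i$, and $D$ is its cardinality. On $Z_i$ we set
\[
V_x=(1-1/r)\lambda_i+\xi_x/r,\qquad\lambda_i=w\cos\alpha_i .
\]
The $\xi_x$ are uniform on $J$, the $\alpha_i$ are uniform on $[0,2\pi]$, and all are independent. Off the traps, $V$ is i.i.d.\ with law $\mu$. On the traps it has a bounded density, so by \eqref{e:mu},
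\begin{equation}\label{e:dom}
\text{the law of $V$ is at most $C'$ times the original law.}
\end{equation}
Let $V^i$ equal $V$ on $R_i$ and a fresh i.i.d.\ potential elsewhere. The \textbf{blocks} are
\[
G_i=G_\Lambda(a_i,b_i)\quad\text{computed with the potential }V^i .
\]
They are independent, and they do not depend on $V_S$.

For $k\in\Z_{\ge0}^N$ let $L_kY=\E_\alpha[e^{ik\cdot\alpha}Y]$. We use the same notation for a single angle. Informally, $L_k$ keeps only those histories that spend time at least $k_i/w$ in the $i$th trap.

We may also fix complex values $\lambda_i\in\cE_{h-\beta}$. By convexity of the ellipse, the resulting potentials define media. If $Y$ is holomorphic in the $\lambda_i$, moving each $\alpha_i$ to $\alpha_i+i(h-\beta)$ gives
\begin{equation}\label{e:shift}
\|L_kY\|\le e^{-(h-\beta)|k|}\sup_{\lambda\in\cE_{h-\beta}^N}\|Y\| .
\end{equation}
In particular, Lemma \ref{l:band} gives, uniformly in $k$,
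\begin{equation}\label{e:blockup}
\|L_kG(0,y)\|\le e^{-t\gamma-(h-\beta)|k|+o(t)},\qquad\|L_{k_i}G_i\|\le e^{-\theta t\gamma-(h-\beta)k_i+o(t)} .
\end{equation}

\begin{proposition}[Factorization]\label{p:factor}
Suppose that $\e$ is small enough in terms of $N$ and $K$. There is a random holomorphic function $c^\circ$ on $\Omega$, independent of $\alpha$, such that $|c^\circ|\le e^{CN\e t}$ on $K$ and, uniformly in $k$,
\[
\Big\|L_k\E_S\big[c^\circ G(0,y)\big]-\prod_iL_{k_i}G_i\Big\|\le\exp\big(-N\theta t\gamma-(h-\beta)|k|-c\e t+o(t)\big).
\]
\end{proposition}

\begin{proof}
By \eqref{e:shift}, it suffices to fix $\lambda\in\cE_{h-\beta}^N$ and show that
\begin{equation}\label{e:factor}
\Big\|\E_S\big[c^\circ G(0,y)\big]-\prod_iG_i\Big\|\le\exp\big(-N\theta t\gamma-c\e t+o(t)\big).
\end{equation}

Apply Lemma \ref{l:extract} to $T\subset S\subset\Z^d$ and the points $0,y$. An ordering of $T$ with nonzero weight must begin and end at end sites of channels. Any other site of $T$ is linked by $B$ only to its two neighbours in its channel. So the ordering runs through each channel in one go. It follows that
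\[
(-1)^N\E_S\big[c_T(V_S,B)G(0,y)\big]=\sum_{\mathcal M}\ \prod_{\{u,u'\}\in\mathcal M}G_\Lambda(u,u').
\]
The sum is over those perfect matchings $\mathcal M$ of the points $a_i,b_i$ that form, together with the channels, a single path from $0$ to $y$.

The matching that pairs each $a_i$ with $b_i$ occurs once. By Lemma \ref{l:decouple}, its term differs from $\prod_iG_i$ by at most the right side of \eqref{e:factor}.

Now take any other matching. An odd number of the $2N$ points lie below the middle of each interval, so some pair straddles that interval. Assign the bands of the interval to such a pair. Some pair also straddles a gap, whose bands are not assigned. For this pair $\Delta_j\ge c\e t$. So Lemma \ref{l:band} bounds the term by the right side of \eqref{e:factor}.

Finally, let $B^\circ$ be the matrix $B$ computed with potential $0$ on the traps, and set $c^\circ=(-1)^Nc_T(V_S,B^\circ)$. It is independent of $\alpha$, and $|B^\circ|_2\le C$ gives $|c^\circ|\le e^{CN\e t}$. The traps are at distance at least $c\theta t$ from $S$. By the resolvent identity and Lemma \ref{l:CT}, $|B-B^\circ|_2\le e^{-c\theta t+o(t)}$. Cauchy's estimate then gives
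\[
|c_T(V_S,B)-c_T(V_S,B^\circ)|\le e^{CN\e t-c\theta t+o(t)}\le e^{-\e t+o(t)},
\]
if $\e$ is small in terms of $N$. Since $\|G(0,y)\|\le e^{-t\gamma+o(t)}$ and $N\theta\le1$, this proves \eqref{e:factor}.
\end{proof}

\subsection{A lower bound for the blocks}

We show that the second bound in \eqref{e:blockup} is nearly sharp. We begin with a statement about one trap $Z=Z_i$.

\begin{lemma}\label{l:trap}
Given $\beta>0$ and $C_0$, the following holds for all large $r$. Let $z\in K$ and $B=A_Z-z-\Pi$, where $A_Z$ is the adjacency matrix of $Z$. Let $\Pi$ be complex symmetric and supported on the boundary sphere of $Z$, with $|\Pi|_2\le C_0$. Suppose that $V_Z+B$ is invertible for all $V_Z\in J^Z$. Then for all $f,f'\in\C^Z$ and $k>2D$,
\[
\sum_{|j-k|\le2D}\E_\xi\big|L_j\,f^T(V_Z+B)^{-1}f'\big|^2\ge c_r|f|_2^2\,|f'|_2^2\,e^{-2k(h+\beta)},
\]
where $c_r>0$ does not depend on $z,\Pi,f,f',k$.
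\end{lemma}

\begin{proof}
Take $f,f'$ to be unit vectors. For diagonal $\zeta$, write $X=(\zeta+B)^{-1}$ and $f^TXf'=P(\zeta)/Q(\zeta)$ with $Q=\det(\zeta+B)$. Then $\deg P<D=\deg Q$.

\textbf{The polynomials $P$ and $Q$ are coprime.} Every edge of $Z$ has an endpoint off the boundary sphere, so $B(s,s')=1$ for $s\sim s'$. Expanding at infinity shows that $X(s,s')\not\equiv0$ for such pairs. The factors of a multi-affine polynomial depend on disjoint sets of variables. Since $\partial_s\partial_{s'}\log Q=-X(s,s')^2$ and $Z$ is connected, $Q$ is irreducible.

Next, $\partial_{s'}(Xf)_s=-X(s,s')(Xf)_{s'}$. So if one coordinate of $Xf$ vanished identically, all would, which is impossible. The same holds for $f'$. Hence $\partial_s(P/Q)=-(Xf)_s(Xf')_s\not\equiv0$, and $P\ne0$. Coprimality follows.

Substitute $\zeta=(1-1/r)\lambda+\xi/r$, and regard $P,Q$ as polynomials in $\lambda$ of formal degrees $D-1$ and $D$. They remain coprime in $\C[\lambda,\xi]$, and the leading coefficient of $Q$ is a nonzero constant. So their resultant $\mathcal R(\xi)$ is a nonzero polynomial. It depends continuously on $(z,\Pi,f,f')$. The argument so far did not use invertibility, so these data range over a compact set. Therefore $\E_\xi|\mathcal R|^2\ge c_r$.

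\textbf{The polynomial $Q$ has a root $u$ with $h_0(u)\le h+\beta$.} The roots are $(z-\nu)/(1-1/r)$, where $\nu$ runs over the eigenvalues of $Y=A_Z+\xi/r-\Pi$. The matrix $Y-A_Z$ has bounded norm, and its squared Hilbert--Schmidt norm is $o(D)$ as $r\to\infty$. Hence $D^{-1}\operatorname{tr}Y^j\to\langle\delta_0,A^j\delta_0\rangle$ for each $j$. Schur's inequality also gives $\sum(\Im\nu)^2=o(D)$. So the eigenvalue distribution of $Y$ converges to the density of states of $A$, uniformly in $\xi$ and $\Pi$. The limit has support $[-2d,2d]$. For large $r$, some $\nu$ is therefore close to the minimizer in the definition of $h(z)$.

\textbf{Conclusion.} Write $\mathcal R=aP+bQ$, where $a,b$ are polynomials in $\lambda$ of degree less than $D$, with coefficients bounded in terms of $r$. Then
\[
\frac{\mathcal R}{\lambda-u}=\frac{aQ}{\lambda-u}\cdot\frac PQ+\frac{bQ}{\lambda-u}.
\]
Both $aQ/(\lambda-u)$ and $bQ/(\lambda-u)$ are polynomials of degree less than $2D$ with bounded coefficients. Multiplication by $\lambda=w\cos\alpha$ shifts Fourier indices by $\pm1$. So for $k>2D$,
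\[
|\mathcal R|\,\big|L_k(\lambda-u)^{-1}\big|\le C_r\max_{|j-k|\le2D}|L_j(P/Q)| .
\]
By invertibility $u\notin J$, and a residue computation gives
\[
|L_k(\lambda-u)^{-1}|=e^{-kh_0(u)}\,|u^2-w^2|^{-1/2}.
\]
Square and average over $\xi$.
\end{proof}

\begin{proposition}\label{p:blocklow}
Given $\beta$, let $r$ be large enough. Then, uniformly in $k>2D$,
\[
\max_{|j-k|\le2D}\|L_jG_i\|\ge e^{-\theta t\gamma-(h+\beta)k-o(t)} .
\]
\end{proposition}

\begin{proof}
Drop the index from $a_i,o_i,b_i$. Apply \eqref{e:schur} to $G_i$ and the set $Z_i$. The first term does not depend on $\alpha_i$, so $L_j$ annihilates it for $j\ge1$. Apply Lemma \ref{l:trap} to the second term, conditionally on the potential outside $Z_i$. For any real potential on $Z_i$ with values in $J$, \eqref{e:schur} and \eqref{e:Bbound} give $|G_\Lambda(a,o)G_\Lambda(o,b)|\le C|f_a|_2|f_b|_2$. So it is enough to show that, for the original i.i.d.\ potential,
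\begin{equation}\label{e:product}
\|G_\Lambda(a,o)G_\Lambda(o,b)\|\ge e^{-\theta t\gamma-o(t)} .
\end{equation}

Fix a small $\sigma>0$. Shorten each half of the $i$th interval by $\sigma$ at both ends. By Lemma \ref{l:harnack}(ii), moving the four endpoints accordingly changes the left side of \eqref{e:product} by a factor of at most $e^{C\sigma t}$. Form the slabs \eqref{e:slab} for the two new intervals, with $\sigma$ in place of $\e$. They are disjoint and do not meet $S$.

For each new interval, take the medium on $\Z^d$ whose potential agrees with the given one on its slab and is fresh elsewhere. The two resulting Green's functions are independent. By \eqref{e:shape}, their product has norm $e^{-(\theta-4\sigma)t\gamma+o(t)}$. The error in Lemma \ref{l:decouple} is exponentially smaller than this. Letting $\sigma\to0$ proves \eqref{e:product}.
\end{proof}

\section{Holomorphic functions of prescribed size}\label{s:cx}

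We use the following case of \citet[Theorem 4.4.2]{Hor90}. Let $U\subset\C$ be bounded and open, and let $\varphi$ be continuous and subharmonic on $U$. If $\int_U|F|^2e^{-2\varphi}<\infty$, then $\bar\partial u=F$ has a solution with
\begin{equation}\label{e:hor}
\int_U|u|^2e^{-2\varphi}\le C_U\int_U|F|^2e^{-2\varphi},
\end{equation}
where $C_U$ depends only on $U$. Applied in each coordinate, this extends to functions with values in a separable Hilbert space.

\begin{lemma}[Mountain pass]\label{l:pass}
Let $U\Subset U^+$ be bounded open sets, and let $\Psi$ be continuous and subharmonic on $U^+$. Suppose that $z_-,z_+\in U$ lie in different components of $\{\Psi<m\}$. For every $\beta>0$ and all large $t$, there is a holomorphic function $f$ on $U$ with
\[
|f'|\le e^{t\Psi},\qquad|f(z_+)-f(z_-)|\ge e^{t(m-\beta)} .
\]
\end{lemma}

\begin{proof}
Choose $0<a<\beta/4$ with $\Psi(z_\pm)<m-3a$. Let $O$ be the component of $z_-$. The sets $\{\Psi\le m-a\}\cap O$ and $\{\Psi\le m-a\}\setminus O$ are disjoint and closed in $U^+$. Take a smooth function $\chi:U^+\to[0,1]$ that equals $0$ on the first and $1$ on the second. Then $\bar\partial\chi$ vanishes where $\Psi<m-a$. On an open set $U'$ with $U\Subset U'\Subset U^+$, \eqref{e:hor} gives $u$ with
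\[
\bar\partial u=\bar\partial\chi,\qquad\int_{U'}|u|^2e^{-2t\Psi}\le Ce^{-2t(m-a)} .
\]
The function $f_0=\chi-u$ is holomorphic.

Around $z\in U$ take a disc in $U'$ of fixed small radius, on which $\Psi$ varies by at most $a$. The $L^2$-norm of $u$ on this disc is at most $Ce^{t(\Psi(z)-m+2a)}$. If $\Psi(z)<m-2a$, then $\chi$ is constant on the disc. So $u$ is holomorphic there, and $|u(z)|$ and $|f_0'(z)|$ obey the same bound. If $\Psi(z)\ge m-2a$, then the $L^2$-norm of $\chi$ also obeys that bound, and again so does $|f_0'(z)|$.

In particular $u(z_\pm)\to0$, so $f_0(z_+)-f_0(z_-)\to1$. Take $f=e^{t(m-3a)}f_0$.
\end{proof}

In the next lemma the $\cH_i$ are separable $L^2$ spaces, and $(\cdot,\cdot)$ is the bilinear pairing.

\begin{lemma}[Division]\label{l:divide}
Let $U^-\Subset U$ be bounded open sets, and let $\varphi$ be continuous and subharmonic near $\bar U$. Fix $N$ and $\beta>0$, and let $t$ be large. Suppose that $g_i:U\to\cH_i$ and $F:U\to\C$ are holomorphic, with
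\[
e^{t(\varphi-\beta)}\le\|g_i\|\le e^{t(\varphi+\beta)}\quad(i=1,\dots,N),\qquad|F|\le e^{(N+1)t\varphi}.
\]
Then there is a holomorphic function $\mathbf c:U^-\to\cH_1\otimes\dots\otimes\cH_N$ with
\[
F=(\mathbf c,\,g_1\otimes\dots\otimes g_N),\qquad\|\mathbf c\|\le e^{t(\varphi+8N\beta)} .
\]
\end{lemma}

\begin{proof}
We divide by one $g=g_i$ at a time, shrinking the domain slightly at each step. So let $F$ be holomorphic with values in a Hilbert space, and let $\|F\|\le e^{jt\varphi}$ with $j\ge2$. It is enough to write $F=(c,g)$ with $\|c\|\le e^{t((j-1)\varphi+8\beta)}$.

Let $e=\bar g/\|g\|^2$, so that $(e,g)=1$ and $(\bar\partial e,g)=0$. The tensor $\Xi=e\otimes\bar\partial e-\bar\partial e\otimes e$ is antisymmetric, and its contraction with $g$ in the first slot is $\bar\partial e$. Cauchy's estimate and the continuity of $\varphi$ give $\|g'\|\le e^{t(\varphi+2\beta)}$ on a smaller domain. Hence
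\[
\|F\otimes\Xi\|\le4e^{t((j-2)\varphi+5\beta)} .
\]
Solve $\bar\partial u=F\otimes\Xi$ by \eqref{e:hor}, with the subharmonic weight $(j-2)t\varphi$. We may take $u$ antisymmetric in the two slots of $\Xi$. Let $\iota_gu$ be its contraction with $g$ in the first of them, and set $c=F\otimes e-\iota_gu$.

Then $\bar\partial c=0$, and $(c,g)=F$ by antisymmetry. Moreover, $e^{-t((j-1)\varphi+6\beta)}c$ has bounded $L^2$-norm. The mean value inequality on small discs gives the pointwise bound.
\end{proof}

\section{The large deviation upper bound}\label{s:upper}

Let $\Gamma$ be a crossing path, and put $I_\Gamma(v)=2\min_{z\in\Gamma}(\gamma_z(v)-\Im z)$. The path $\Gamma$ and its mirror image form a closed contour that winds once around $\Sigma$. With the clockwise orientation,
\begin{equation}\label{e:dunford}
\langle\delta_x,e^{-itH}\delta_0\rangle=\frac1{2\pi i}\oint e^{-izt}G(0,x;z)\,dz .
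\end{equation}
We have $|e^{-izt}|=e^{t\Im z}$ and $\gamma_{\bar z}=\gamma_z$. So \eqref{e:shape} and Minkowski's inequality give
\begin{equation}\label{e:upper}
\nu_t(x)\le(2+|x|)^{C_\Gamma}e^{-tI_\Gamma(x/t)} .
\end{equation}
Each $I_\Gamma$ is continuous and satisfies $I_\Gamma(v)\ge c_\Gamma|v|-C_\Gamma$. Hence $I=\sup_\Gamma I_\Gamma$ has compact sub-level sets.

Let $F$ be closed and $a<\inf_FI$. By \eqref{e:upper} for one fixed path, there is a ball outside which $X_t/t$ lies with probability at most $e^{-at}$ for large $t$. The part of $F$ in this ball is covered by finitely many open sets $\{I_\Gamma>a\}$. By \eqref{e:upper}, it has probability at most $e^{-at+o(t)}$. This proves the upper bound in Theorem \ref{t:main}.

\section{The large deviation lower bound}\label{s:lower}

By Proposition \ref{p:I}, every neighbourhood of $0$ contains nonzero points where $I$ is arbitrarily small. So it suffices to treat $v\ne0$, and by symmetry we may assume $v_1\ge v_j\ge0$. We keep the notation of Section \ref{s:blocks}. Let $\cI=I(v)/2$, fix $0<\delta<1/10$, and set $\mathcal P=\P(|X_t-y|\le\delta t)$. We prove that for all large $t$,
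\begin{equation}\label{e:goal}
\mathcal P\ge e^{-2t(\cI+7\delta)} .
\end{equation}
Since $y=tv+O(1)$ and $\delta$ is arbitrary, this gives the lower bound in Theorem \ref{t:main}.

\subsection{The weight and the contour}

Choose a crossing path $\Gamma_0$ on which $\Im z-\gamma\le-\cI+\delta$, and let $h_*=\min_{\Gamma_0}h$. Choose $R>2M$ so large that
\[
\Gamma_0\subset\{|z|<R\},\qquad(M/R)^\delta\le e^{-\cI-2},\qquad\gamma\ge2\cI+10\ \text{ on }\{|z|=R\}.
\]
Then choose $0<\kappa\le\delta h_*/80$ so that $\kappa(1/h+|z|^2)\le\delta$ on $\Gamma_0$ and on this circle. Define
\[
\psi(z)=-\gamma_z(v)+\kappa\big(1/h(z)+|z|^2\big).
\]
This function is continuous and subharmonic on $\Omega$, and convex on each component of $\R\setminus\Sigma$. By \eqref{e:gbounds}, it tends to $+\infty$ at $\Sigma$ and at infinity. Hence $\{\Im z\ge0,\ \psi\le2\}$ lies in a set
\[
K_0=\{\Im z\ge0,\ |z|\le R',\ \dist(z,\Sigma)\ge1/R'\}.
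\]
For large $R'$ this set is compact, contains a disc, and has connected complement. Choose bounded open sets with
\[
K_0\subset U^-\Subset U\Subset U^+\Subset\C\setminus\{|\Re z|\le M,\ \Im z\le0\}.
\]
Let $K\subset\Omega$ be a compact set containing $U^+$, the circle $\{|z|=R\}$, $\Gamma_0$ and its mirror image.

Constants $c,C$ may depend on all the choices so far. We now choose $\eta,N,\e,\beta,r$, in this order. The numbers $\eta,\e,\beta$ are small, and $N,r$ are large, in terms of what precedes them. Finally $t\to\infty$. Let
\[
\Psi(z)=\Im z+(N+1)\theta\,\psi(z),\qquad m=\inf_\Gamma\max_\Gamma\Psi,
\]
where the infimum is over crossing paths.

We have $|(N+1)\theta-1|\le1/N$. So every crossing path on which $\Psi\le1$ lies in $K_0$. Also, $\Psi$ is within $\delta$ of $\Im z+\psi$ on $K$. The path $\Gamma_0$ and the definition of $\cI$ now give
\begin{equation}\label{e:m}
-\cI-\delta\le m\le3\delta,\qquad\Psi(\pm R)<m .
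\end{equation}
Take a crossing path on which $\Psi\le m+\beta$, and extend it along the real axis to the points $\pm R$. By convexity, the extended path $\Gamma$ still has $\Psi\le m+\beta$. In particular, $\Gamma\subset K_0$.

Every polygonal path from $-R$ to $R$ in $U^+$ contains a crossing path, since it cannot pass below $\Sigma$. So Lemma \ref{l:pass} applies with $z_\pm=\pm R$. With $F=e^{izt}f'$, we obtain a holomorphic function on $U$ such that
\begin{equation}\label{e:F}
|F|\le e^{(N+1)\theta t\psi},\qquad\Big|\int_\Gamma e^{-izt}F\,dz\Big|\ge e^{t(m-\beta)} .
\end{equation}

\subsection{Expressing $F$ through the Green's function}

Let $k_{\max}=\lceil t\max_K\kappa/h^2\rceil$ and $W_k=2\sqrt{\theta t\kappa k}$. Then $W_k-hk\le\theta t\kappa/h$, with equality at $k=\theta t\kappa/h^2$. Let
\[
\mathbf u(z)=\Big(\frac{(2\theta t\kappa)^{j/2}z^j}{\sqrt{j!}}\Big)_{j\ge0},\qquad\text{so that}\qquad\|\mathbf u(z)\|_{\ell^2}=e^{\theta t\kappa|z|^2}.
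\]
Define
\[
g_i(z)=\big(e^{W_k}L_kG_i(z)\big)_{0\le k\le k_{\max}}\otimes\mathbf u(z).
\]
This is a holomorphic function with values in an $L^2$ space $\cH_i$, which is taken over the indices $k,j$ and the randomness of $L_kG_i$. By \eqref{e:blockup} and Proposition \ref{p:blocklow},
\[
e^{t(\theta\psi-C\beta)}\le\|g_i\|\le e^{t(\theta\psi+C\beta)}\qquad\text{on }K .
\]
Let $\mathbf g=g_1\otimes\dots\otimes g_N$. Lemma \ref{l:divide} with $\varphi=\theta\psi$ gives a holomorphic function $\mathbf c$ on $U^-$ such that
\[
F=(\mathbf c,\mathbf g),\qquad\|\mathbf c\|\le e^{t(\theta\psi+CN\beta)} .
\]

The blocks are independent. So we may regard $\mathbf c$ and $\mathbf g$ as random vectors that depend on neither $\alpha$ nor $V_S$. The pairing consists of an expectation and a sum over indices.

For $k\in\{0,\dots,k_{\max}\}^N$ let $W(k)=\sum_iW_{k_i}$, and define
\[
\mathbf G(z)=\big(e^{W(k)}L_kG(0,y;z)\big)_k\otimes\mathbf u(z)^{\otimes N}.
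\]
There are polynomially many $k$, and $|k|\le CNt$. By \eqref{e:blockup} and Proposition \ref{p:factor}, on $K$ we have
\begin{equation}\label{e:Gbounds}
\|\mathbf G\|\le e^{t(N\theta\psi+CN\beta)},\qquad\big\|\E_S[c^\circ\mathbf G]-\mathbf g\big\|\le e^{t(N\theta\psi-c\e+CN\beta)} .
\end{equation}
Since $\mathbf c$ does not depend on $V_S$, we have $(\mathbf c,\E_S[c^\circ\mathbf G])=(c^\circ\mathbf c,\mathbf G)$. Therefore, on $\Gamma$,
\begin{equation}\label{e:err1}
\big|e^{-izt}\big|\,\big|F-(c^\circ\mathbf c,\mathbf G)\big|\le e^{t(m-c\e+CN\beta)} .
\end{equation}

\subsection{Polynomial coefficients}

The function $c^\circ\mathbf c$ is holomorphic on $U^-$, and its norm is at most $e^{Ct/N}$. We use the Bernstein--Walsh theorem \citep[Theorem 6.3.1]{Ran}: a holomorphic function bounded by $1$ on $U^-$ is within $Ce^{-cn}$ on $K_0$ of a polynomial of degree at most $n$. The approximants are interpolation polynomials with fixed nodes, so the statement also holds for functions with values in a Hilbert space.

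We get a polynomial $\mathbf P$ of degree at most $\eta t$, independent of $\alpha$, such that
\[
\|c^\circ\mathbf c-\mathbf P\|\le e^{t(C/N-c\eta)}\qquad\text{on }K_0 .
\]
By \eqref{e:Gbounds}, on $\Gamma$ we have
\begin{equation}\label{e:err2}
\big|e^{-izt}\big|\,\big|(c^\circ\mathbf c-\mathbf P,\mathbf G)\big|\le e^{t(m+C/N-c\eta)} .
\end{equation}
Since $K_0$ contains a disc, Cauchy's estimates for the coefficients give
\[
\|\mathbf P(z)\|\le e^{C\eta t}\le e^{\delta t}\qquad\text{for }|z|\le R .
\]

Close $\Gamma$ by the lower half of the circle $\{|z|=R\}$. There $|e^{-izt}|\le1$ and $N\theta\psi\le-\cI-4$. So this arc contributes at most $e^{-t(\cI+3)}$ to the integral below. By the order in which the parameters were chosen, the errors \eqref{e:err1} and \eqref{e:err2} are exponentially smaller than $e^{t(m-\beta)}$. Hence \eqref{e:m} and \eqref{e:F} give
\begin{equation}\label{e:closed}
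\Big|\oint e^{-izt}(\mathbf P,\mathbf G)\,dz\Big|\ge e^{-t(\cI+2\delta)} .
\end{equation}

\subsection{Proof of the lower bound in Theorem \ref{t:main}}

Let $F_k(z)$ be the pairing of the $k$th component of $\mathbf P(z)$ with $\mathbf u(z)^{\otimes N}$, taken over the indices only. It is a random entire function, independent of $\alpha$, and $\|F_k(z)\|\le e^{2\delta t}$ for $|z|\le R$. The integral in \eqref{e:closed} equals $\sum_ke^{W(k)}Y_k$, where
\[
Y_k=\oint e^{-izt}\,\E\big[F_k(z)\,L_kG(0,y;z)\big]\,dz .
\]
So for some $k$,
\begin{equation}\label{e:onek}
e^{W(k)}|Y_k|\ge e^{-t(\cI+3\delta)} .
\end{equation}

\textbf{The weight $W(k)$ is small.} The integrand of $Y_k$ is holomorphic on $\Omega$. So we may move the contour to $\Gamma_0$ and its mirror image. By \eqref{e:blockup}, and since $\beta\le h_*/2$,
\[
|Y_k|\le\exp\big(-t(\cI-4\delta)-h_*|k|/2\big).
\]
Together with \eqref{e:onek}, this gives $W(k)-h_*|k|/2\ge-7\delta t$. By the Cauchy--Schwarz inequality, $W(k)\le2\sqrt{t\kappa|k|}$. If $W(k)\ge\delta t$, it would follow that
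\[
\frac{h_*|k|}2\ge\frac{h_*\delta}{8\kappa}\,W(k)\ge10\,W(k).
\]
Then $W(k)-h_*|k|/2\le-9\delta t$, a contradiction. So $W(k)<\delta t$, and
\begin{equation}\label{e:Ylow}
|Y_k|\ge e^{-t(\cI+4\delta)} .
\end{equation}

\textbf{Return to the dynamics.} Write $F_k(z)=\sum_ja_jz^j$, so that $\|a_j\|\le e^{2\delta t}R^{-j}$. As in \eqref{e:dunford},
\[
Y_k=2\pi i\sum_{j\ge0}\E\Big[a_j\,e^{ik\cdot\alpha}\,\langle\delta_y,H^je^{-itH}\delta_0\rangle\Big],
\]
where $H$ has the potential of Section \ref{s:blocks}. This potential is real with values in $J$, so each matrix element is at most $M^j$ in modulus. For $j\le\delta t$, the vector $H^j\delta_y$ is supported within distance $\delta t$ of $y$. So by \eqref{e:dom}, the matrix element then has $L^2$-norm at most $C'M^j\sqrt{\mathcal P}$. Since $R>2M$,
\[
|Y_k|\le C'e^{2\delta t}\Big(\sqrt{\mathcal P}+(M/R)^{\delta t}\Big)\le C'e^{2\delta t}\Big(\sqrt{\mathcal P}+e^{-t(\cI+2)}\Big).
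\]
Comparing with \eqref{e:Ylow} gives \eqref{e:goal} for large $t$. This completes the proof of Theorem \ref{t:main}. \qed

\end{document}
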